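\documentclass[twoside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[a4paper]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ttt}{\mathfrak{t}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\git}{/\!\!/}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cdh}{\mathrm{cdh}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
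\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Vector bundles and Du Bois complexes on quotients\\ by reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a complex reductive group $G$ and a $G$-module $V$, we express the first cohomology of the Du Bois complex $\DB^1$ of $V\git G$ through covariants $V\to\g^*$. We deduce that projective modules over rings of invariants need not be free, or even stably free, and that Boutot's theorem has no higher Du Bois analogue. The quotients $V\git G$ are all pre-$1$-Du Bois, or all carry only stably trivial vector bundles, exactly when the identity component of $G$ is a torus. Both properties fail for the invariants of six or more $n\times n$ matrices with $n\geq 3$. For the invariants of a linear and a cubic binary form we write down a family of pairwise stably non-isomorphic bundles of rank two.
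\end{abstract}

\section*{Introduction}

Vector bundles on affine space are trivial, by the theorem of Quillen and Suslin \cite{quillen,suslin}. Gubeladze \cite{gub} proved the same for normal affine toric varieties, as Anderson had conjectured. This covers the quotient $V\git G=\Spec\C[V]^G$ of any representation of a torus. Whether it remains true for other reductive groups is a special case of the equivariant Serre problem \cite{bh,kraft}, because vector bundles on $V\git G$ correspond to $G$-vector bundles on $V$ whose fiber at the origin is a trivial representation. Non-trivial $G$-vector bundles on representations were found by Schwarz \cite{schwarz}, Knop \cite{knop}, and Masuda and Petrie \cite{mp}. In the examples known to us, $G$ acts non-trivially on that fiber. Every $G$-vector bundle on $V$ becomes trivial after a suitable representation is added \cite{bh}, but this operation does not descend to the quotient. We know of no earlier answer to the question for $V\git G$.

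There is a related local question. By Boutot's theorem \cite{boutot}, $V\git G$ has rational singularities, so it is Du Bois \cite{kovacs}. Shen, Venkatesh and Vo \cite{svv} introduced the stronger \textit{pre-$m$-Du Bois} conditions. Finite quotient singularities and toric varieties satisfy them for all $m$ \cite{dubois,gnpp}. Kim, Perlman and Raychaudhury \cite{kpr} recently proved that generic determinantal varieties, which are quotients by $\GL_k$, are pre-$2$-Du Bois but in general not pre-$3$-Du Bois. This leaves the cases $m=1,2$ of a higher Boutot theorem. The two questions are linked by the work of Corti\~nas, Haesemeyer, Walker and Weibel \cite{chww} on the $K$-theory of graded rings (for finite groups, see also \cite{satshen}).

We answer both questions in the negative, for every reductive group whose identity component is not a torus. The obstruction is a module of covariants that can be computed by classical invariant theory.

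Section \ref{sec:back} collects what we need about quotients, Du Bois complexes and $K$-theory, and introduces null covariants (Definition \ref{def:null}).

Section \ref{sec:cartan} sets up the method. We map the Du Bois complex of the quotient to a complex of covariants. We also recall, with proof, a weight criterion of Teleman for the vanishing of cohomology along the strata of the null cone (Proposition \ref{prop:weight}).

Section \ref{sec:main} contains the general results. The central one identifies $H^1(V\git G,\DB^1)$ with the module of null covariants modulo exact ones (Theorem \ref{thm:main}). This module is a direct summand of $K_0(V\git G)$. When the stabilizers outside the null cone are finite, we determine all Du Bois cohomology and the whole of $K_0$ (Theorem \ref{thm:stable}). We then find the groups for which the two questions have a positive answer (Theorem \ref{thm:groups}). For disconnected groups our result concerns stable triviality. We do not decide whether vector bundles on quotients by finite non-abelian groups are actually trivial.

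Section \ref{sec:classical} treats classical rings of invariants. We give explicit non-trivial bundles on a quotient of dimension three, with a proof that does not use Du Bois complexes (Theorem \ref{thm:explicit}). We also show that rings of matrix invariants have projective modules that are not stably free (Theorem \ref{thm:matrix}), and that moduli spaces of vector bundles on curves are in general not pre-$1$-Du Bois (Corollary \ref{cor:moduli}).

\section{Quotients and null covariants}\label{sec:back}

The ground field is $\C$. A variety is a reduced separated scheme of finite type. We denote by $G$ a reductive group, possibly disconnected, with identity component $G^\circ$ and Lie algebra $\g$. All $G$-modules are finite-dimensional. For a smooth affine $G$-variety $W$ we write $\pi:W\to X=W\git G$ for the quotient. We identify modules over $\C[X]$ with quasi-coherent sheaves on $X$.

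We use Luna's slice theorem \cite{luna} in the following form. Let $w\in W$ have a closed orbit. Its stabilizer $H$ is reductive, and the $H$-module $M=T_wW/\g w$ is called the \textit{slice module}. There is a smooth affine $H$-stable locally closed subvariety $S\ni w$ and an equivariant map $S\to M$ sending $w$ to $0$, such that
\begin{equation}\label{eq:luna}
W\git G\longleftarrow S\git H\longrightarrow M\git H
\end{equation}
are \'etale, and the maps $G\times^HS\to W$ and $S\to M$ are obtained from them by base change.

Each $\xi\in\g$ gives a vector field on $W$. Let $\Sigma_W\subset\g\times W$ be the zero scheme of $(\xi,w)\mapsto \xi w\in T_wW$. Its points are the pairs with $\xi$ in the stabilizer $\g_w$. The ring $\C[\Sigma_W]^G$ is graded by the degree in $\xi$. Its part of degree one is
\[
Q(W)=\operatorname{coker}\bigl(\iota:\Omega^1(W)^G\longrightarrow(\C[W]\otimes\g^*)^G\bigr),
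\qquad \langle\iota(\alpha)(w),\xi\rangle=\alpha_w(\xi w).
\]

\begin{definition}\label{def:null}
A covariant $s:W\to\g^*$ is \textit{null} if $\langle s(w),\g_w\rangle=0$ for all $w\in W$. It is \textit{exact} if it lies in the image of $\iota$. We write $N(W)\subset Q(W)$ for the $\C[X]$-module of null covariants modulo exact ones.
\end{definition}

Equivalently, $N(W)$ is the degree one part of the nilradical of $\C[\Sigma_W]^G$.

\medskip

For a variety $X$, let $\DB^p_X$ be its $p$th Du Bois complex \cite{dubois,gnpp}. It is the derived direct image of $\Omega^p$ from a hyperresolution of $X$. Its cohomology sheaves are coherent and lie in degrees $\geq0$. We write $H^q(X,\DB^p)$ for its hypercohomology. The variety is \textit{pre-$m$-Du Bois} if $\HH^q(\DB^p_X)=0$ for all $q>0$ and $p\leq m$. We need the following standard facts.

\begin{itemize}
\item[(D1)] The complex $\DB^p_X$ is the derived direct image, from the $h$-topology or the cdh-topology, of the sheafification of $\Omega^p$. It is functorial for all morphisms, commutes with \'etale base change, satisfies the K\"unneth formula, and equals $\Omega_X^p$ if $X$ is smooth \cite{dubois,gnpp,hj}.
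\item[(D2)] We have $\HH^q(\DB^p_X)=0$ for $p+q>\dim X$ \cite{gnpp}.
\item[(D3)] If a finite group $F$ acts on an affine variety $Y$, then $H^q(Y/F,\DB^p)=H^q(Y,\DB^p)^F$ \cite{dubois}. Normal toric varieties are pre-$m$-Du Bois for all $m$ \cite[V.4]{gnpp}. Hence the same holds for $V\git G$ when $V$ is a $G$-module and $G^\circ$ is a torus.
\item[(D4)] For any $G$-module $V$ we have $H^q(V\git G,\DB^0)=0$ for $q>0$ \cite{boutot,kovacs}.
\end{itemize}

Let $\widetilde K_0(X)$ be the kernel of the rank map on $K_0(X)$, and put $\widetilde K_{-m}(X)=K_{-m}(X)$ for $m>0$. For a connected affine variety, $\widetilde K_0(X)=0$ means that every vector bundle is stably trivial. Set
\[
T^{p,q}(X)=H^q_{\cdh}(X,\Omega^p_{/\Q})\big/d\,H^q_{\cdh}(X,\Omega^{p-1}_{/\Q}).
\]
The next statement is \cite[Theorem 1.2]{chww} in the case of a normal ring.

\begin{theorem}\label{thm:chww}
Let $X=\Spec R$, where $R=\C\oplus R_1\oplus R_2\oplus\cdots$ is a finitely generated normal graded domain. For all $m\geq0$,
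\[
\widetilde K_{-m}(X)\cong\bigoplus_{p\geq0,\ p+m\geq1}T^{p,p+m}(X).
\]
\end{theorem}

\begin{proposition}\label{prop:K}
Suppose that $H^j(X,\DB^i)=0$ for all $i<p$ and $j\geq q$. Then $T^{p,q}(X)\cong H^q(X,\DB^p)$. In particular, for every $G$-module $V$ and every $m\geq0$, the group $H^{m+1}(V\git G,\DB^1)$ is a direct summand of $\widetilde K_{-m}(V\git G)$.
\end{proposition}

\begin{proof}
On smooth varieties, and hence as a cdh-sheaf, $\Omega^p_{/\Q}$ has a natural filtration with quotients $\Omega^{p-i}_{\C/\Q}\otimes_\C\Omega^i$ for $0\leq i\leq p$. By (D1) and the hypothesis, the quotients with $i<p$ have no cohomology in degrees $q$ and $q+1$. So $H^q_{\cdh}(X,\Omega^p_{/\Q})=H^q(X,\DB^p)$. The same filtration gives $H^q_{\cdh}(X,\Omega^{p-1}_{/\Q})=0$. For the last claim take $p=1$, and use (D4) and Theorem \ref{thm:chww}.
\end{proof}

\section{The Cartan complex}\label{sec:cartan}

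Let $W$ be a smooth affine $G$-variety with quotient $X$. Contraction with vector fields gives a complex $L=[\Omega^1_W\to\OO_W\otimes\g^*]$ of equivariant vector bundles, in degrees $0$ and $1$. Its exterior powers are
\[
\textstyle\bigwedge^pL=\bigl[\Omega^p_W\to\Omega^{p-1}_W\otimes\g^*\to\cdots\to\OO_W\otimes\Sym^p\g^*\bigr].
\]
The \textit{Cartan complex} $\CC^p=(\pi_*\bigwedge^pL)^G$ is a complex of coherent sheaves on $X$, in degrees $0,\dots,p$. The group $H^p(X,\CC^p)$ is the part of $\C[\Sigma_W]^G$ of degree $p$ in $\xi$. In particular $H^1(X,\CC^1)=Q(W)$.

Let $\epsilon:W_\bullet\to X$ be the nerve of the action, with terms $G^i\times W$. The complex $R\epsilon_*\Omega^p_{W_\bullet}$ computes the Hodge cohomology of the stack $[W/G]$, and it is canonically isomorphic to $\CC^p$ (see \cite{totaro}; taking invariants is exact here). The terms of $W_\bullet$ are smooth. So by (D1), pulling back along $\epsilon$ in the $h$-topology gives a morphism
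\[
\gamma^p:\DB^p_X\longrightarrow\CC^p
\]
in the derived category of $\OO_X$-modules. It is natural in the pair $(G,W)$. By (D3) it is an isomorphism when $G$ is finite.

\begin{lemma}\label{lem:slice}
In the situation of \eqref{eq:luna}, consider the maps $\HH^q(\gamma^p)$ and the inclusion $N\subset Q$ for each of the pairs $(G,W)$ and $(H,M)$. Their pullbacks to $S\git H$ are the corresponding maps and inclusion for $(H,S)$.
\end{lemma}

\begin{proof}
The complexes $\DB^p_X$ and $\CC^p$, the ring $\C[\Sigma_W]^G$ and its nilradical all commute with \'etale base change on $X$. It remains to compare $(G,W)$ with $(H,S)$ when $W=G\times^HS$.

In this case $G$-invariant sections of an equivariant bundle on $W$ are the same as $H$-invariant sections of its restriction to $S$. The map $L_W|_S\to L_S$ is surjective. Its kernel is acyclic, because the conormal bundle of $S$ maps isomorphically onto $\OO_S\otimes(\g/\h)^*$. So the Cartan complexes are quasi-isomorphic. Every point of $W$ is conjugate to a point $s\in S$, and $\g_s=\h_s$. Hence null covariants correspond to each other.
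\end{proof}

We will compare both sides of $\gamma^p$ with their restrictions to an open set. The tool is a weight argument of Teleman \cite{teleman}, in the form for complexes given by Halpern-Leistner \cite{hl}. We include the proof to fix the signs.

Let $D$ be a connected reductive group acting on a smooth variety $W$, not necessarily affine. For a one-parameter subgroup $\lambda$ of $D$, let $P$ be the parabolic subgroup whose Lie algebra is the sum of the $\lambda$-weight spaces of weight $\geq0$. We call a smooth closed $D$-stable subvariety $S\subset W$ a \textit{$\lambda$-stratum} if there is a $P$-stable subvariety $Y\subset S$ such that:
\begin{itemize}
\item the map $D\times^PY\to S$ is an isomorphism;
\item the map $y\mapsto\lim_{t\to0}\lambda(t)y$ makes $Y$ a bundle of affine spaces over its fixed locus $Y^\lambda$;
\item the normal bundle $\nu$ of $S$ has negative $\lambda$-weights along $Y^\lambda$.
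\end{itemize}

\begin{proposition}\label{prop:weight}
Let $S$ be a $\lambda$-stratum and $F$ a bounded complex of equivariant vector bundles on $W$. Suppose that all $\lambda$-weights of $H^*(F|_z)\otimes\det\nu_z$ are negative, for every $z\in Y^\lambda$. Then $H^*_S(W,F)^D=0$.
\end{proposition}

\begin{proof}
The only non-zero local cohomology sheaf of $\OO_W$ along $S$ has an exhaustive equivariant filtration with quotients $\det\nu\otimes\Sym^j\nu$, for $j\geq0$. So it suffices to prove $H^*(S,E)^D=0$, where $E=F|_S\otimes\det\nu\otimes\Sym^j\nu$. These groups are the $P$-equivariant cohomology of $E|_Y$.

Let $\mathfrak u$ be the Lie algebra of the unipotent radical of $P$. For a rational $P$-module $M$, the group $H^a(P,M)$ is a subquotient of the part of $\bigwedge^a\mathfrak u^*\otimes M$ of $\lambda$-weight zero. The weights of $\mathfrak u^*$ are negative. It is therefore enough to show that all weights of $H^*(Y,E)$ are negative.

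Push $E|_Y$ forward to $Y^\lambda$, and filter it by the powers of the ideal $I$ of $Y^\lambda$ in $Y$. The weights of $I$ are negative, so the filtration is finite in each weight. Its quotients are $(I^a/I^{a+1})\otimes E|_{Y^\lambda}$. The part of $E|_{Y^\lambda}$ of any weight $\geq0$ is a bounded complex of vector bundles with exact fibers, so it is locally split exact. Thus the quotients are exact in all weights $\geq0$.
\end{proof}

\section{Du Bois complexes and $K$-theory of quotients}\label{sec:main}

We first prove two lemmas about a $G$-module $V$. Write $V=V^G\oplus V'$, and let $\Gm$ act trivially on $V^G$ and by scalars on $V'$. Put
\[
X=V\git G,\qquad Z=V^G\subset X,\qquad U=X\setminus Z.
\]
A cohomology class has \textit{degree} $k$ if pulling back by $t\in\Gm$ multiplies it by $t^k$. We indicate the degree by a subscript. Let $\chi$ be the standard character of $\Gm$. Classes of degree $k$ are then the invariant classes after twisting by $\chi^k$.

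\begin{lemma}\label{lem:DB}
The groups $H^q(X,\DB^p)$ and $H^q(U,\DB^p)$ are direct sums of their homogeneous parts.
\begin{itemize}
\item[(a)] For $k>0$, the restriction $H^q(X,\DB^p)_k\to H^q(U,\DB^p)_k$ is an isomorphism.
\item[(b)] We have $H^q(X,\DB^p)_k=0$ for $k<0$, and $H^q(X,\DB^p)_0=H^q(Z,\Omega^p)$.
\end{itemize}
\end{lemma}

\begin{proof}
By equivariant resolution of singularities, $X$ has a $\Gm$-equivariant hyperresolution whose terms $X_a$ are smooth and projective over $X$. This gives the first assertion.

(a) Let $Z_a\subset X_a$ be the preimage of $Z$. By the spectral sequence of the hyperresolution, it suffices to show that $H^*_{Z_a}(X_a,\Omega^p)_k=0$ for $k>0$. Put $\lambda(t)=t^{-1}$. As $X_a\to X$ is proper, $Z_a$ consists of the points $y$ for which $\lim_{t\to0}\lambda(t)y$ exists. By \cite{bb} it is the disjoint union of the attracting sets of the fixed components. Since $X_a$ is quasi-projective, these sets can be ordered so that each is a $\lambda$-stratum in the open complement of the earlier ones.

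At a fixed point $z$, the conormal space $\nu_z^*$ is the sum of all positive weight spaces in $T^*_zX_a$. So the weights of $\bigwedge^pT_z^*X_a\otimes\det\nu_z$ are at most zero. The character $\chi^k$ has weight $-k$. Proposition \ref{prop:weight} therefore applies to $\Omega^p\otimes\chi^k$ on each stratum.

(b) The action extends to a morphism $\mathbb A^1\times X\to X$, $(t,x)\mapsto a_t(x)$. By the K\"unneth formula, $a_t^*c$ is a polynomial in $t\in\C$ for each class $c$. So there are no negative degrees, and $a_0^*$ is the projection to degree zero. The map $a_0$ is a retraction of $X$ onto $Z$, which gives the claim.
\end{proof}

\begin{lemma}\label{lem:cartan}
Let $k>0$.
\begin{itemize}
\item[(a)] The restriction $H^q(X,\CC^p)_k\to H^q(U,\CC^p)_k$ is an isomorphism.
\item[(b)] An element of $\C[\Sigma_V]^G$ of degree $k$ vanishes at every point $(\xi,v)\in\Sigma_V$ with $\pi(v)\in Z$.
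\end{itemize}
\end{lemma}

\begin{proof}
Put $D=G^\circ\times\Gm$. The set $\pi^{-1}(Z)$ is the common zero set of the $G^\circ$-invariants of positive degree, that is, the unstable locus for the character $\chi$ of $D$. We use its Kempf--Hesselink stratification \cite{kempf,hesselink,hoskins}. Each stratum is a $\lambda$-stratum $S=D\times^PY$ in the open complement of the earlier ones. Here $\langle\chi,\lambda\rangle<0$, and $Y$ is open in the sum $V_{\geq0}$ of the non-negative weight spaces of $\lambda$.

(a) Let $z\in Y^\lambda$. Since $D\times^PY\to S$ is an isomorphism, the map $\g_{<0}\to V_{<0}$, $\xi\mapsto\xi z$, is injective with cokernel $\nu_z$. Its dual is the part of positive weight in $L|_z=[V^*\to\g^*]$. Thus $L|_z$ is the direct sum of $\nu_z^*$ in degree $0$, an acyclic complex, and a complex with weights $\leq0$.

Positive exterior powers of an acyclic complex are acyclic. So every weight of $H^*(\bigwedge^pL|_z)$ is at most the weight of $\det\nu_z^*$. As $\chi^k$ has negative weight, Proposition \ref{prop:weight} applies to $\bigwedge^pL\otimes\chi^k$ on each stratum. Hence the local cohomology of $\bigwedge^pL$ along $\pi^{-1}(Z)$ has no $G^\circ$-invariants of degree $k$. It has no $G$-invariants of degree $k$ either, and (a) follows.

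(b) Let $\sigma$ be such an element. We may assume that $v\in Y$ for some stratum. The stabilizer of $v$ then lies in $P$, so $\lambda(t)(\xi,v)$ has a limit as $t\to0$. But $\sigma(\lambda(t)(\xi,v))=t^{k\langle\chi,\lambda\rangle}\sigma(\xi,v)$, and the exponent is negative. Hence $\sigma(\xi,v)=0$.
\end{proof}

We come to the main technical result. Horizontal invariant forms, which appear in part (a), were studied by Brion \cite{brion}. We need that part for the induction; the new information is in part (b).

\begin{theorem}\label{thm:main}
Let $W$ be a smooth affine $G$-variety and $X=W\git G$.
\begin{itemize}
\item[(a)] For all $p$, the map $\gamma^p$ induces an isomorphism $H^0(X,\DB^p)\cong H^0(X,\CC^p)$.
\item[(b)] The map $\gamma^1$ induces an isomorphism
\[
H^1(X,\DB^1)\cong N(W).
\]
\end{itemize}
\end{theorem}

\begin{proof}
Both statements concern maps of coherent sheaves on $X$, so they can be checked \'etale locally. By Noetherian induction we assume them for all proper reductive subgroups of $G$. By Lemma \ref{lem:slice}, they hold near the image of any closed orbit that is not a fixed point. The same lemma reduces the case of a fixed point to that of a $G$-module $W=V$.

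We use the notation introduced above. No fixed point maps to $U$, so the sheaf versions of (a) and (b) hold on $U$. The maps in the theorem preserve degrees, and we treat each degree $k\geq0$ separately.

Let $k=0$. The degree zero part of the Cartan complex has terms $\Omega^{p-q}(Z)\otimes(\Sym^q\g^*)^G$ and zero differential. So (a) follows from Lemma \ref{lem:DB}(b). A null covariant of degree zero factors through $V^G$, where all stabilizers equal $\g$, so it is zero. Thus $N(V)_0=0=H^1(Z,\Omega^1)$, which is (b).

Let $k>0$. By Lemmas \ref{lem:DB}(a) and \ref{lem:cartan}(a), we may compute both sides of $\gamma^p$ on $U$. This proves (a). For (b), let $\mathcal K$ be the sheaf $\HH^0(\DB^1_U)=\HH^0(\CC^1|_U)$. Write $\mathcal N\subset\mathcal Q$ for the sheaves defined by $N(V)\subset Q(V)$. The hypercohomology spectral sequences give a commutative diagram with exact rows:
\[
\begin{array}{ccccccccc}
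0&\to&H^1(U,\mathcal K)&\to&H^1(U,\DB^1)&\to&H^0(U,\mathcal N)&\to&H^2(U,\mathcal K)\\
&&\|&&\downarrow&&\cap&&\|\\
0&\to&H^1(U,\mathcal K)&\to&H^1(U,\CC^1)&\to&H^0(U,\mathcal Q)&\to&H^2(U,\mathcal K).
\end{array}
\]
The second vertical map is therefore injective, and its image is the preimage of $H^0(U,\mathcal N)$. So $H^1(X,\DB^1)_k$ is identified with the classes in $Q(V)_k$ that are null over $U$. By Lemma \ref{lem:cartan}(b), such a class is null over $Z$ as well. These classes thus form $N(V)_k$.
\end{proof}

Combining this with Proposition \ref{prop:K}, we obtain a criterion in terms of invariant theory.

\begin{corollary}\label{cor:crit}
For every $G$-module $V$, the group $N(V)$ is a direct summand of $\widetilde K_0(V\git G)$. If some null covariant is not exact, then $V\git G$ is not pre-$1$-Du Bois, and it carries uncountably many stable isomorphism classes of vector bundles.
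\end{corollary}

Under an extra hypothesis the description is complete. The hypothesis holds, for instance, for any sum of spaces of binary forms of odd degrees.

\begin{theorem}\label{thm:stable}
Let $\dim G>0$, and let $V$ be a $G$-module in which every point outside the null cone has a finite stabilizer. Put $X=V\git G$. Then for all $p$ and all $q>0$,
\[
H^q(X,\DB^p)\cong\bigoplus_{k>0}H^q(X,\CC^p)_k .
\]
Moreover, $\widetilde K_0(X)$ is isomorphic to the additive group of the nilradical of $\C[\Sigma_V]^G$, and $K_{-m}(X)=0$ for $m>0$.
\end{theorem}

\begin{proof}
Here $V^G=0$, so $\pi^{-1}(Z)$ is the null cone. By Lemma \ref{lem:slice} and the case of finite groups, $\gamma^p$ is an isomorphism on $U$. The first claim follows from Lemmas \ref{lem:DB} and \ref{lem:cartan}(a).

In particular $H^q(X,\DB^p)=0$ for $q>p$. Theorem \ref{thm:chww} and Proposition \ref{prop:K} now show that $K_{-m}(X)=0$ for $m>0$, and that
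\[
\widetilde K_0(X)\cong\bigoplus_{p,k>0}H^p(X,\CC^p)_k.
\]
The right side is the part of $\C[\Sigma_V]^G$ of positive degree in both $\xi$ and $v$. At every point of $\Sigma_V$, either $\xi=0$ or $v$ is in the null cone. So this part is nilpotent, by Lemma \ref{lem:cartan}(b). It is the whole nilradical, since the nilradical is bigraded and the parts with $p=0$ and with $k=0$ are the reduced rings $\C[V]^G$ and $\C[\g]^G$.
\end{proof}

To treat arbitrary groups, we transfer non-vanishing from subgroups.

\begin{lemma}\label{lem:transfer}
Let $V$ be a $G$-module, and let $v\in V$ have a closed orbit with stabilizer $H$. Let $M_0$ be a direct summand of the slice module $M$ at $v$. If $H^q(M_0\git H,\DB^1)\neq0$, then the stalk of $\HH^q(\DB^1_{V\git G})$ at $\pi(v)$ is non-zero.
\end{lemma}

\begin{proof}
The variety $M_0\git H$ is a retract of $M\git H$. So $H^q(M\git H,\DB^1)\neq0$ by functoriality. The support of this module is closed and stable under scaling, so it contains the vertex. Now use \eqref{eq:luna}.
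\end{proof}

Let $R_d$ be the $\SL_2$-module of binary forms of degree $d$ in $e_1,e_2$. Let $T$ be the diagonal torus, with Lie algebra $\ttt$. For even $d$, the space $R_d^T$ is spanned by $(e_1e_2)^{d/2}$. The non-trivial element of the Weyl group $\mathfrak W$ acts on it by $(-1)^{d/2}$, and on $\ttt$ by $-1$.

\begin{proposition}\label{prop:binary}
Let $G=\SL_2$.
\begin{itemize}
\item[(a)] If $V=R_4^{\oplus3}$, then $H^1(V\git G,\DB^1)\neq0$.
\item[(b)] If $V=R_d$ with $d\geq6$ and $d\equiv2\pmod4$, then $H^2(V\git G,\DB^1)\neq0$ and $H^3(V\git G,\DB^1)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) We work in multidegree $(1,1,1)$. By the Clebsch--Gordan rule, $R_4^{\otimes3}$ contains $R_0$ once and $R_2\cong\g^*$ three times. So the covariants $V\to\g^*$ form a space of dimension $3$. The invariant $1$-forms also form a space of dimension $3$, since we may differentiate any one of the three arguments of the trilinear invariant. The total differential of that invariant lies in the kernel of $\iota$. Hence $Q(V)\neq0$.

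We claim that $N(V)=Q(V)$. It suffices to check that any $\sigma\in Q(V)$ vanishes at the points $(\xi,v)\in\Sigma_V$ with closed orbit. The stabilizer of such a point is reductive, and $\xi$ is central in its Lie algebra. So $\xi$ is semisimple, and we may assume $0\neq\xi\in\ttt$. Then $v\in V^T$ is fixed by $\mathfrak W$. This gives $\sigma(\xi,v)=\sigma(-\xi,v)=-\sigma(\xi,v)$, as required. Now apply Theorem \ref{thm:main}.

(b) Put $\ell=V^T$, a line with coordinate $u$. A non-zero point of $\ell$ has a closed orbit with stabilizer $T$. All other non-zero closed orbits have finite stabilizers. By \eqref{eq:luna}, (D3) and Theorem \ref{thm:main}(a), the complex $\DB^1_U$ is the single sheaf $\mathcal K=\HH^0(\CC^1|_U)$.

Restricting functions from $\Sigma_V$ to $\ttt\times\ell$ gives a map of $\C[X]$-modules
\[
Q(V)\longrightarrow(\ttt^*\otimes\C[\ell])^{\mathfrak W}.
\]
We claim that it is an isomorphism over $U$. Both sides vanish away from the image of $\ell$. Let $S$ be a slice at a non-zero point of $\ell$. After base change to $S\git T$, the line $\ell$ becomes $(G\times^TS)^T=N_G(T)\times^TS^T$. So the right side becomes $\ttt^*\otimes\C[S^T]$. By Lemma \ref{lem:slice}, the left side becomes $Q(S)$ for the group $T$. This is also $\ttt^*\otimes\C[S^T]$, because $S^T$ is the zero scheme of the vector field that generates the action of $T$. The claim follows.

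Let $\mathcal Q$ be the sheaf defined by $Q(V)$. By the claim, $H^1(U,\mathcal Q)=0$ and
\[
H^0(U,\mathcal Q)=\ttt^*\otimes u\,\C[u^2,u^{-2}].
\]
For $k>0$, Lemma \ref{lem:cartan}(a) gives $H^1(U,\CC^1)_k=Q(V)_k$ and $H^q(U,\CC^1)_k=0$ for $q\geq2$. The triangle $\mathcal K\to\CC^1\to\mathcal Q[-1]$ on $U$ then shows that
\[
H^2(U,\mathcal K)_k\cong\operatorname{coker}\bigl(Q(V)_k\to H^0(U,\mathcal Q)_k\bigr),\qquad H^3(U,\mathcal K)_k=0.
\]
Since $d\neq2$, there is no linear covariant $V\to\g^*$. So the cokernel is non-zero for $k=1$. Lemma \ref{lem:DB} completes the proof.
\end{proof}

\begin{theorem}\label{thm:groups}
For a reductive group $G$, the following are equivalent:
\begin{itemize}
\item[(a)] $G^\circ$ is a torus;
\item[(b)] for every $G$-module $V$, the quotient $V\git G$ is pre-$m$-Du Bois for all $m$;
\item[(c)] for every $G$-module $V$, the quotient $V\git G$ is pre-$1$-Du Bois;
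\item[(d)] for every $G$-module $V$, all vector bundles on $V\git G$ are stably trivial;
\item[(e)] for every $G$-module $V$, we have $K_{-1}(V\git G)=0$.
\end{itemize}
If $G$ is connected, one may replace ``stably trivial'' by ``trivial'' in (d).
\end{theorem}

\begin{proof}
By (D3), (a) implies (b). Clearly (b) implies (c). It also implies (d) and (e), by Theorem \ref{thm:chww} and Proposition \ref{prop:K}.

Suppose that (a) fails. Then $G$ has a closed subgroup $H$ isomorphic to $\SL_2$ or $\PGL_2$. In both cases $R_4$ and $R_6$ are $H$-modules. The variety $G/H$ is affine, so it is a closed orbit $Gv$ in some $G$-module $V_1$. Choose a $G$-module $V_2$ whose restriction to $H$ contains $R_4^{\oplus3}\oplus R_6$, and put $V=V_1\oplus V_2$. The slice module at $(v,0)$ contains $V_2$. By Lemma \ref{lem:transfer} and Proposition \ref{prop:binary}, both $H^1(V\git G,\DB^1)$ and $H^2(V\git G,\DB^1)$ are non-zero. So (c) fails, and by Proposition \ref{prop:K} so do (d) and (e).

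The last sentence follows from Gubeladze's theorem \cite{gub}.
\end{proof}

\begin{corollary}
For every $m\geq1$, the quotient of $R_6^{\oplus m}$ by $(\SL_2)^m$ has $K_{-m}\neq0$.
\end{corollary}

\begin{proof}
Let $X=R_6\git\SL_2$, which has dimension $4$. By (D2), (D4) and Proposition \ref{prop:binary}(b), we have $H^j(X,\DB^i)=0$ for $j>2i$, and $H^2(X,\DB^1)\neq0$. By the K\"unneth formula, $X^m$ satisfies the same vanishing, and $H^{2m}(X^m,\DB^m)\neq0$. So $T^{m,2m}(X^m)\neq0$ by Proposition \ref{prop:K}, and Theorem \ref{thm:chww} applies.
\end{proof}

\section{Classical rings of invariants}\label{sec:classical}

Let $G=\SL_2$, and let $\omega$ be an invariant symplectic form on $R_1$. We view an element of $V=R_1\oplus R_3$ as a pair $(v,f)$, where $f$ is a symmetric trilinear form on $R_1$. Define covariants $A,B:V\to\sll(R_1)$, of bidegrees $(1,1)$ and $(0,2)$, by
\[
\omega(u,Au')=f(v,u,u'),\qquad \omega(v,Bv)=\det A .
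\]
Thus $A$ is the polar of $f$ with respect to $v$, and $B$ is the Hessian of $f$. Put
\[
x=\omega(v,Av),\qquad y=\omega(v,Bv),\qquad z=\omega(Av,Bv),\qquad w=-\det B.
\]
Up to scalars, these are the four basic covariants of the binary cubic \cite{gy}, and
\[
\C[V]^G=\C[x,y,z,w]/(z^2+y^3-x^2w).
\]

The bundles in the next theorem come from kernels of equivariant surjections between trivial bundles, a construction used by Masuda and Petrie \cite{mp}. We distinguish them by an invariant with values in $Q(V)$.

\begin{theorem}\label{thm:explicit}
Let $X=(R_1\oplus R_3)\git\SL_2$. For $c\in\C$, let $E_c$ be the vector bundle of rank two on $X$ that is glued from trivial bundles on $\{y\neq0\}$ and $\{1+c^2y\neq0\}$ by the matrix
\[
\begin{bmatrix}1&0\\0&1\end{bmatrix}+\frac cy\begin{bmatrix}z&-xw\\x&-z\end{bmatrix}.
\]
If $E_c$ and $E_{c'}$ are stably isomorphic, then $c=c'$. In particular, $E_c$ is not stably trivial for $c\neq0$.
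\end{theorem}

\begin{proof}
Consider the equivariant map of bundles on $V$
\[
\phi_c:\OO_V\otimes(R_1\oplus\C^2)\to\OO_V\otimes R_1,\qquad (u,a,b)\mapsto(1+cA)u-av-bBv.
\]
Where $1+c^2y\neq0$, the map $1+cA$ is invertible. Where $y\neq0$, the vectors $v,Bv$ are a basis of $R_1$. So $\phi_c$ is surjective. Its kernel is trivialized by $(a,b)$ on the first set, and by the coordinates of $u$ in the basis $v,Bv$ on the second. Both trivializations are $G$-invariant. We have $yAv=zv+xBv$, and $A$ has trace $0$ and determinant $y$. This determines the matrix of $A$ in that basis, and shows that the matrix of $1+cA$ is the one in the statement. Hence $\ker\phi_c=\pi^*E_c$.

Next we define the invariant. Let $\rho:\g\to\operatorname{End}(M)$ be the action on a $G$-module $M$, and let $h$ be an equivariant automorphism of $\OO_V\otimes M$. With $\partial$ the Euler derivation of $\C[V]$, put
\[
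\theta(h)=\bigl[\xi\mapsto\tr\bigl(\rho(\xi)\,h^{-1}\partial h\bigr)\bigr]\in Q(V).
\]
By equivariance, $[\rho(\xi),h]$ is the derivative of $h$ along the vector field $\xi$. So $h$ commutes with $\rho(\xi)$ modulo the ideal of $\Sigma_V$. It follows that $\theta(h_1h_2)=\theta(h_1)+\theta(h_2)$. Also $\theta(h\oplus1)=\theta(h)$.

Exact sequences of $G$-vector bundles on $V$ split, and every such bundle is a summand of some $\OO_V\otimes M$. So the equivariant group $K_1^G(V)$ is the direct limit of the abelianized automorphism groups of the bundles $\OO_V\otimes M$, and $\theta$ is a homomorphism on it. By homotopy invariance \cite{thomason}, the map $K_1^G(\mathrm{pt})\to K_1^G(V)$ is an isomorphism. Since $\theta$ kills constant automorphisms, we conclude that
\begin{equation}\label{eq:theta}
\theta(h)=0\quad\text{for all }h.
\end{equation}

Now suppose that $E_c\oplus\OO_X^r\cong E_{c'}\oplus\OO_X^r$. Put $M=R_1\oplus\C^{2+r}$, and extend $\phi_c$ and $\phi_{c'}$ by zero to $\OO_V\otimes M$. They are split surjections with equivariantly isomorphic kernels. So $\phi_{c'}h=\phi_c$ for some equivariant automorphism $h$.

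Write $h_{ij}$ for the part of $h$ of bidegree $(i,j)$. The map $h_{00}$ preserves both summands of $M$, and it is the identity on $R_1$. Since $\operatorname{End}(M)$ does not contain $R_3$, none of $h$, $h^{-1}$, $\phi_{c'}$ has a part of bidegree $(0,1)$. Comparing the parts of bidegree $(1,1)$ in $\phi_{c'}h=\phi_c$, we find that the block of $h_{11}$ in $\operatorname{End}(R_1)$ is $(c-c')A$. Hence the part of $\theta(h)$ of bidegree $(1,1)$ is the class of
\[
\xi\longmapsto2\tr\bigl(\rho(\xi)h_{00}^{-1}h_{11}\bigr)=2(c-c')\tr(\xi A).
\]
There is no invariant $1$-form of bidegree $(1,1)$, because $(R_1\otimes R_3)^G=0$. So \eqref{eq:theta} forces $c=c'$.
\end{proof}

\begin{remark}
Dimension three is the smallest possible. A quotient $V\git G$ of dimension at most one is an affine space, and one of dimension two is a quotient of $\C^2$ by a finite linear group \cite{gurjar}. In these cases $\widetilde K_0=0$ by Theorem \ref{thm:groups}.
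\end{remark}

We turn to simultaneous conjugation. Here the Jacobi identity provides a null covariant that is not exact.

\begin{proposition}\label{prop:lie}
Let $G$ be a connected simple group with $\g\not\cong\sll_2$, and put $d=\dim\g-2$. Then $N(\g^{\oplus d})\neq0$.
\end{proposition}

\begin{proof}
Identify $\g$ with $\g^*$ by the Killing form $\kappa$. Choose an orthonormal basis $e_1,\dots,e_{d+2}$, and let $\det$ be the corresponding volume form. Define a multilinear alternating covariant $s:\g^{\oplus d}\to\g$ by
\[
\kappa\bigl(s(x_1,\dots,x_d),\xi\bigr)=\sum_j\det\bigl(x_1,\dots,x_d,e_j,[\xi,e_j]\bigr).
\]
Since $\g\not\cong\sll_2$, every non-zero adjoint orbit has dimension at least $4$. So if $\xi\neq0$ commutes with all $x_i$, then the $x_i$ lie in a space of dimension at most $d-2$, and $s(x_1,\dots,x_d)=0$. Thus $s$ is null.

For a multilinear map $r:\g^{\oplus d}\to\g$, put
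\[
\Lambda(r)=\sum_{\tau\in\mathfrak S_{d+2}}\operatorname{sgn}(\tau)\,
\kappa\bigl(r(e_{\tau(1)},\dots,e_{\tau(d)}),[e_{\tau(d+1)},e_{\tau(d+2)}]\bigr).
\]
A $1$-form of multidegree $(1,\dots,1)$ can be written as $\sum_i\kappa(a_i,dx_i)$, where $a_i$ does not involve $x_i$. Its image under $\iota$ is $\sum_i[x_i,a_i]$. We have
\[
\kappa\bigl([x_i,a_i],[y,z]\bigr)=-\kappa\bigl(a_i,[x_i,[y,z]]\bigr),
\]
and the alternation of this over $x_i,y,z$ is zero by the Jacobi identity. So $\Lambda$ vanishes on exact multilinear covariants.

On the other hand, with $a=\tau(d+1)$ and $b=\tau(d+2)$, the definition of $s$ gives
\[
s(e_{\tau(1)},\dots,e_{\tau(d)})=2\operatorname{sgn}(\tau)\,[e_a,e_b].
\]
Therefore
\[
\Lambda(s)=2\,d!\sum_{a,b}\kappa\bigl([e_a,e_b],[e_a,e_b]\bigr)=-2\,d!\sum_a\kappa(e_a,e_a)=-2\,d!\dim\g\neq0,
\]
and $s$ is not exact.
\end{proof}

\begin{theorem}\label{thm:matrix}
Each of the following quotients has $H^1(\DB^1)\neq0$. So it is not pre-$1$-Du Bois, and its coordinate ring has finitely generated projective modules that are not stably free.
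\begin{itemize}
\item[(a)] $\g^{\oplus d}\git G$, where $G$ is connected and simple, $\g\not\cong\sll_2$, and $d\geq\dim\g-2$.
\item[(b)] $\sll_n^{\oplus d}\git\GL_n$ and $\mathfrak{gl}_n^{\oplus d}\git\GL_n$, where either $n\geq3$ and $d\geq6$, or $n\geq9$ and $d\geq2$.
\end{itemize}
\end{theorem}

\begin{proof}
The consequences follow from the non-vanishing by Proposition \ref{prop:K}. For $d=\dim\g-2$, part (a) follows from Proposition \ref{prop:lie} and Theorem \ref{thm:main}. For larger $d$, apply Lemma \ref{lem:transfer} at the origin. In particular $H^1(\sll_3^{\oplus6}\git\GL_3,\DB^1)\neq0$.

For (b), Lemma \ref{lem:transfer} at the origin reduces us to $\sll_n^{\oplus d}$. By the same lemma, it suffices to find a closed orbit with stabilizer $H=\GL_3\times\GL_l$ whose slice module contains six copies of the representation $\sll_3$ of the first factor. Recall that a tuple of matrices has a closed orbit when it defines a semisimple module.

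Let $n\geq3$ and $d\geq6$. Take $(x,0,\dots,0)$, where $x$ is a traceless diagonal matrix with centralizer $\GL_3\times\GL_{n-3}$. The slice module is $(\h\cap\sll_n)\oplus\sll_n^{\oplus(d-1)}$, which contains $d$ copies of $\sll_3$.

Let $n\geq9$ and $d\geq2$. Take the direct sum of three copies of an irreducible tuple of traceless $3\times3$ matrices and the zero tuple of size $n-9$. Its stabilizer is $\GL_3\times\GL_{n-9}$. The multiplicity of $\sll_3$ is $9$ in $\sll_n$, and it is $8$ in the tangent space $\mathfrak{gl}_n/\h$ of the orbit. So in the slice module it is $9d-8\geq10$.
\end{proof}

\begin{corollary}\label{cor:moduli}
Let $C$ be a smooth projective curve of genus $g$. Suppose that either $r\geq3$ and $g\geq6$, or $r\geq9$ and $g\geq2$. Then the moduli space of semistable vector bundles of rank $r$ and trivial determinant on $C$ is not pre-$1$-Du Bois at the trivial bundle.
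\end{corollary}

\begin{proof}
By \cite{laszlo}, the moduli space at the trivial bundle is \'etale locally isomorphic to $\sll_r^{\oplus g}\git\GL_r$ at the vertex. The support of $\HH^1(\DB^1)$ on this quotient is closed and stable under scaling. It is non-empty by Theorem \ref{thm:matrix}, so it contains the vertex.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bh} H.~Bass and W.~Haboush, \emph{Some equivariant $K$-theory of affine algebraic group actions}, Comm. Algebra \textbf{15} (1987), 181--217.

\bibitem{bb} A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. \textbf{98} (1973), 480--497.

\bibitem{boutot} J.-F.~Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. \textbf{88} (1987), 65--68.

\bibitem{brion} M.~Brion, \emph{Differential forms on quotients by reductive group actions}, Proc. Amer. Math. Soc. \textbf{126} (1998), 2535--2539.

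\bibitem{chww} G.~Corti\~nas, C.~Haesemeyer, M.~E.~Walker, and C.~Weibel, \emph{$K$-theory of cones of smooth varieties}, J. Algebraic Geom. \textbf{22} (2013), 13--34.

\bibitem{dubois} P.~Du Bois, \emph{Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France \textbf{109} (1981), 41--81.

\bibitem{gy} J.~H.~Grace and A.~Young, \emph{The algebra of invariants}, Cambridge University Press, Cambridge, 1903.

\bibitem{gub} J.~Gubeladze, \emph{Anderson's conjecture and the maximal monoid class over which projective modules are free}, Math. USSR-Sb. \textbf{63} (1989), 165--180.

\bibitem{gnpp} F.~Guill\'en, V.~Navarro Aznar, P.~Pascual Gainza, and F.~Puerta, \emph{Hyperr\'esolutions cubiques et descente cohomologique}, Lecture Notes in Mathematics, vol.~1335, Springer, Berlin, 1988.

\bibitem{gurjar} R.~V.~Gurjar, \emph{On a conjecture of C.~T.~C.~Wall}, J. Math. Kyoto Univ. \textbf{31} (1991), 1121--1124.

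\bibitem{hl} D.~Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. \textbf{28} (2015), 871--912.

\bibitem{hesselink} W.~H.~Hesselink, \emph{Desingularizations of varieties of nullforms}, Invent. Math. \textbf{55} (1979), 141--163.

\bibitem{hoskins} V.~Hoskins, \emph{Stratifications associated to reductive group actions on affine spaces}, Q. J. Math. \textbf{65} (2014), 1011--1047.

\bibitem{hj} A.~Huber and C.~J\"order, \emph{Differential forms in the h-topology}, Algebr. Geom. \textbf{1} (2014), 449--478.

\bibitem{kempf} G.~R.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem{kpr} H.~Kim, M.~Perlman, and D.~Raychaudhury, \emph{Higher Du Bois singularities for determinantal varieties}, arXiv:2612.02858.

\bibitem{knop} F.~Knop, \emph{Nichtlinearisierbare Operationen halbeinfacher Gruppen auf affinen R\"aumen}, Invent. Math. \textbf{105} (1991), 217--220.

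\bibitem{kovacs} S.~J.~Kov\'acs, \emph{Rational, log canonical, Du Bois singularities: on the conjectures of Koll\'ar and Steenbrink}, Compositio Math. \textbf{118} (1999), 123--133.

\bibitem{kraft} H.~Kraft, \emph{$G$-vector bundles and the linearization problem}, Group actions and invariant theory, CMS Conf. Proc., vol.~10, Amer. Math. Soc., 1989, pp.~111--123.

\bibitem{laszlo} Y.~Laszlo, \emph{Local structure of the moduli space of vector bundles over curves}, Comment. Math. Helv. \textbf{71} (1996), 373--401.

\bibitem{luna} D.~Luna, \emph{Slices \'etales}, Bull. Soc. Math. France M\'em. \textbf{33} (1973), 81--105.

\bibitem{mp} M.~Masuda and T.~Petrie, \emph{Stably trivial equivariant algebraic vector bundles}, J. Amer. Math. Soc. \textbf{8} (1995), 687--714.

\bibitem{quillen} D.~Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

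\bibitem{satshen} M.~Satriano and W.~Shen, \emph{$K$-regularity for finite quotient singularities}, arXiv:2609.21043.

\bibitem{schwarz} G.~W.~Schwarz, \emph{Exotic algebraic group actions}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{309} (1989), 89--94.

\bibitem{svv} W.~Shen, S.~Venkatesh, and A.~D.~Vo, \emph{On $k$-Du Bois and $k$-rational singularities}, arXiv:2306.03977.

\bibitem{suslin} A.~A.~Suslin, \emph{Projective modules over polynomial rings are free}, Dokl. Akad. Nauk SSSR \textbf{229} (1976), 1063--1066.

\bibitem{teleman} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000), 1--43.

\bibitem{thomason} R.~W.~Thomason, \emph{Algebraic $K$-theory of group scheme actions}, Algebraic topology and algebraic $K$-theory, Ann. of Math. Stud., vol.~113, Princeton University Press, 1987, pp.~539--563.

\bibitem{totaro} B.~Totaro, \emph{Hodge theory of classifying stacks}, Duke Math. J. \textbf{167} (2018), 1573--1621.

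\end{thebibliography}

\end{document}
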